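# The Pavlides–Wellner conjecture and the minimax rate of the multivariate Grenander estimator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pavlides and Wellner conjectured that the maximum likelihood estimator (MLE) of a bounded, compactly supported scale mixture of uniform densities on $(0,\infty)^d$ has squared Hellinger error $n^{-2/3}$, up to logarithms, in every dimension. We show that the conjecture is true for $d=2$ and false for every $d\ge3$. For $d\ge3$ the minimax rate is exactly $n^{-d/(2d-1)}$, and the MLE attains it with no logarithmic loss. The main step is to determine the Hellinger bracketing entropy of multivariate distribution functions. We also prove the companion conjecture on the size of the MLE at the origin.

## 1. Introduction

Fix $d\ge2$. Inequalities between vectors are coordinatewise, and $\mathbf 1=(1,\dots,1)$. For $\theta\in(0,\infty)^d$ put $|\theta|=\theta_1\cdots\theta_d$ and $u_\theta=1_{(0,\theta]}/|\theta|$. The class $\mathcal P$ of *scale mixtures of uniforms* consists of the densities
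$$
p(x)=\int u_\theta(x)\,dG(\theta)=\mu([x,\infty)),\qquad d\mu(\theta)=dG(\theta)/|\theta|, \tag{1}
$$
where $G$ is a probability measure on $(0,\infty)^d$. Write $p(0)=\sup p=\int|\theta|^{-1}dG$. Let $\mathcal P(B,M)$ be the set of $p\in\mathcal P$ that are bounded by $B$ and vanish outside $(0,M]^d$.

Let $X_1,X_2,\dots$ be i.i.d. with density $p_0\in\mathcal P$, and let $\hat p_n$ maximize $\prod_{i\le n}p(X_i)$ over all of $\mathcal P$. This multivariate Grenander estimator was introduced by Pavlides and Wellner [PW], who proved its existence and consistency. Put $h^2(p,q)=\int(\sqrt p-\sqrt q)^2$.

**Conjecture A** ([PW, Conjecture 2]; also [GW13, §5.3(b)]). If $p_0\in\mathcal P(B,M)$, then $h^2(\hat p_n,p_0)=O_P(n^{-2/3}(\log n)^{c_d})$ for some $c_d$ depending only on $d$.

**Conjecture B** ([GW13, §5.3(a)]). If $p_0(0)<\infty$, then $\hat p_n(0)=O_P((\log n)^{\beta_d})$ for some $\beta_d$.

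### Previous results

The best results on Conjecture A that we know of are due to Kim, Kur and Guntuboyina [KKG]. They proved
$$E\,h^2(\hat p_n,p_0)\lesssim n^{-2/3}(\log n)^{4d-2}$$
under the extra assumption that $p_0$ is bounded away from zero on $[0,M]^d$. They weakened this assumption to $1/p_0\in L_q$ for some $q>1$, on the cube or on a few rectangles carrying almost all the mass, and left its removal open. They also proved a minimax lower bound of order $n^{-2/3}(\log n)^{(d-1)/3}$.

Their upper bound uses Gao's estimate $\varepsilon^{-1}(\log(1/\varepsilon))^{2(d-1)}$ for the $L_r$ bracketing entropy of distribution functions [G]. In Hellinger distance, that estimate directly gives only $\varepsilon^{-2}$ up to logarithms.

### New results

Set
$$
\gamma=\frac d{2d-1},\qquad \alpha=\frac{d-1}{d},\qquad
\kappa=\begin{cases}7,&d=2,\\0,&d\ge3,\end{cases}
\qquad \varepsilon_n^2=\Big(\frac{(\log n)^\kappa}{n}\Big)^{\gamma}.
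$$
Thus $\varepsilon_n^2=n^{-2/3}(\log n)^{14/3}$ for $d=2$, and $\varepsilon_n^2=n^{-d/(2d-1)}$ for $d\ge3$.

**Theorem 1 (upper bound).** Suppose that $p_0\in\mathcal P$ satisfies
$$
\int\sum_{i=1}^d(x_i^\tau+x_i^{-\tau})\,p_0(x)\,dx\le V \tag{2}
$$
for some $\tau>0$ and $V<\infty$. There are $C,c>0$, depending only on $d,\tau,V$, such that for all $n\ge2$ and $t\ge C\varepsilon_n$,
$$
P\big(h(\hat p_n,p_0)\ge t\big)\le Ce^{-cnt^2},\qquad E\,h^2(\hat p_n,p_0)\le C\varepsilon_n^2 .
$$

Condition (2) holds uniformly on $\mathcal P(B,M)$ with $\tau=1/2$. It also allows unbounded densities and unbounded supports.

**Theorem 2 (lower bounds).** Let $BM^d>1$.

(a) There is $c=c(d,B,M)>0$ such that every estimator $\tilde p_n$ satisfies $\sup_{p_0\in\mathcal P(B,M)}E\,h^2(\tilde p_n,p_0)\ge c\,n^{-\gamma}$.

(b) For every sequence of estimators $(\tilde p_n)$ there are a fixed $p_0\in\mathcal P(B,M)$ and a constant $C$ such that, almost surely,
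$$h^2(\tilde p_n,p_0)\ge n^{-\gamma}e^{-C\sqrt{\log n}}\quad\text{for all large }n.$$

(c) For every sequence of estimators $(\tilde p_n)$ and every positive sequence $a_n\to0$, there is a fixed $p_0\in\mathcal P(B,M)$ for which $h^2(\tilde p_n,p_0)$ is not $O_P(a_nn^{-\gamma})$.

These two theorems settle Conjecture A.

* **For $d=2$ it is true.** The exponent $14/3$ also improves the exponent $6$ obtained in [KKG] under their extra assumption. We do not determine the optimal power of the logarithm.
* **For $d\ge3$ it is false**, for the MLE and for every other estimator, because $\gamma<2/3$. For $BM^d>1$,
$$
\inf_{\tilde p_n}\sup_{p_0\in\mathcal P(B,M)}E\,h^2(\tilde p_n,p_0)\;\asymp\;\sup_{p_0\in\mathcal P(B,M)}E\,h^2(\hat p_n,p_0)\;\asymp\;n^{-d/(2d-1)} .
$$

The rate comes from an entropy theorem. For a finite measure $\nu$ on $[0,1)^d$, let $F_\nu(x)=\nu([0,x])$ for $x\in[0,1)^d$. Let $\mathcal F$ be the class of all $F_\nu$ with $\nu$ of mass at most one. Write $H(\varepsilon,\mathcal G)$ for the logarithm of the least number of brackets of $L_2([0,1)^d)$-width at most $\varepsilon$ that cover a class $\mathcal G$. Put $\ell(\varepsilon)=\log(e+1/\varepsilon)$.

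**Theorem 3 (entropy).** The class $\sqrt{\mathcal F}=\{\sqrt F:F\in\mathcal F\}$ satisfies
$$
H(\varepsilon,\sqrt{\mathcal F})\le C_d\,\varepsilon^{-2\alpha}\ell(\varepsilon)^\kappa\qquad\text{for all }\varepsilon>0,
$$
and $H(\varepsilon,\sqrt{\mathcal F})\ge C_d^{-1}\varepsilon^{-2\alpha}$ for all small $\varepsilon$. For $d\ge3$ its exact order is therefore $\varepsilon^{-2(d-1)/d}$.

Finally, Conjecture B holds with $\beta_d=d$.

**Theorem 4 (the origin).** If $p_0(0)<\infty$, then for $n\ge2$ and $t>0$,
$$P\big(\hat p_n(0)>t\,p_0(0)(2\log n)^d\big)\le 1/t+d/n .$$

### Method

We start from two devices in Salomond's analysis of Bayesian mixtures of uniforms on the half-line [S]. He cuts off the region where the density is about to vanish and works with truncated mixtures. He also uses monotonicity to turn closeness to $p_0$ into a pointwise bound, which controls local entropy in an unbounded model.

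The second device is used directly in Section 4. The first needs a multiscale version, since in dimension $d$ a density can vanish along an unknown hypersurface. In Section 3 we truncate the mixing measure at every height and at every distance from the corresponding level set. Far from the level set, the truncated measure has small mass. Close to it, the region to be approximated has small volume. Balancing these two gains gives the exponent in Theorem 3.

Throughout, $|A|$ is the volume of a set $A$ and $\|\cdot\|$ is the maximum norm on $\mathbb Z^d$. In Sections 2 and 3, the constants $C$ and those implied by $\lesssim$ depend only on $d$.

## 2. Two counting lemmas

Let $\Gamma_L=\{0,\dots,L-1\}^d$. An *antichain* is a set of pairwise incomparable elements. A *down-set* is a set that contains everything below each of its elements. A *diagonal* is a nonempty set of the form $\Gamma_L\cap(z+\mathbb Z\mathbf 1)$. We use two standard facts.

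* The diagonals partition $\Gamma_L$, and there are at most $dL^{d-1}$ of them. Indeed, each starts at a point with a zero coordinate.
* There are at most $4^{L^{d-1}}$ down-sets in $\Gamma_L$ (see [MS]). Indeed, each of the $L^{d-2}$ parallel planar sections of a down-set is described by a lattice path with $2L$ steps.

For a single antichain, a bound of the following form appears in [FRT, Theorem 2.2]. We give a direct proof for fixed $d$.

**Lemma 1.** Let $L$ be a power of two, $A=L^{d-1}$, $q\ge1$ an integer, and $0<s\le1$. The number of $q$-tuples of possibly empty antichains in $\Gamma_L$ whose sizes sum to at most $sqA$ is at most $\exp\{CqAs\log(e/s)\}$.

*Proof.* Let $N_k$ be the number of antichains of size $k$. Then $N_0=1$, and $N_k=0$ for $k>A$. For $1\le k\le A$, let $r$ be the least power of two with $r^{d-1}\ge k$. Then $r\le L$ and $r^{d-1}\le2^{d-1}k$.

Divide $\Gamma_L$ into $r^d$ congruent cubical blocks, indexed by $\Gamma_r$. Given an antichain, let $D\subset\Gamma_r$ be the down-set generated by the blocks that it meets. If it meets block $z$, then $z+\mathbf1\notin D$, since otherwise it would contain two comparable points. So each block that it meets is the last element of $D$ on its diagonal. The antichain therefore lies in a set that is determined by $D$ and has at most $dr^{d-1}(L/r)^d=dL^d/r$ points. Since $r\ge k^{1/(d-1)}$ and $d/(d-1)\le2$,
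$$
N_k\le4^{r^{d-1}}\Big(\frac{edL^d}{rk}\Big)^k\le\Big(\frac{CA}{k}\Big)^{2k}\le\Big(\frac{(CA)^k}{k!}\Big)^2 .
$$
Hence $\sum_kN_ks^{2k}\le e^{2CAs}$. The number of tuples in question is at most
$$s^{-2sqA}\Big(\sum_kN_ks^{2k}\Big)^q\le s^{-2sqA}e^{2CqAs}.\qquad\square$$

For a measure $\nu$ on $[0,1)^d$ and a given $L$, define
$$
\Phi_\nu(z)=\min\{1,\nu([0,z/L))\},\qquad z\in\{0,\dots,L\}^d .
$$

**Lemma 2.** Let $L=2^J$, $A=L^{d-1}$ and $s,\eta\in(0,1]$. The measures on $[0,1)^d$ of mass at most $sA$ can be partitioned into at most
$$\exp\{C\eta^{-1}sA\log^{2d+1}(e/s)\}$$
classes so that $\max_z|\Phi_\nu(z)-\Phi_{\nu'}(z)|\le\eta$ whenever $\nu$ and $\nu'$ are in the same class.

*Proof.* A dyadic box has *shape* $j\in\{0,\dots,J\}^d$ if it is a product of dyadic subintervals of $[0,1)$, closed on the left and open on the right, of lengths $2^{j_i}/L$. By the binary expansions of the $z_i$, each box $[0,z/L)$ is a disjoint union of dyadic boxes, with at most one of each shape.

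Order the boxes of shape $j$ by their lower corners. This identifies them with a subposet of $\Gamma_L$. Deleting any one coordinate is injective on an antichain. If we delete a coordinate while keeping one at which $j$ is maximal, we see that an antichain of boxes of shape $j$ has at most $A2^{-\|j\|}$ elements.

Put
$$
s_j=\min(s,2^{-\|j\|}),\qquad \Lambda=\sum_j\sqrt{s_j},\qquad q_j=\Big\lceil\frac{\Lambda}{\eta\sqrt{s_j}}\Big\rceil\le\frac{2\Lambda}{\eta\sqrt{s_j}} .
$$
Then $\sum_j1/q_j\le\eta$. At most $d(v+1)^{d-1}$ shapes have $\|j\|=v$, so
$$
\Lambda\lesssim\sqrt s\,\log^d(e/s),\qquad\sum_j\sqrt{s_j}\log(e/s_j)\lesssim\sqrt s\,\log^{d+1}(e/s). \tag{3}
$$

*The code.* For each shape $j$, place $\lfloor q_j\nu(R)\rfloor$ tokens on every box $R$ of that shape. Perform $q_j$ rounds. In round $r$, let $S_{j,r}$ be the set of minimal elements among the boxes that still carry a token, and remove one token from each of them. The code of $\nu$ is the list of all the $S_{j,r}$. Two measures are in the same class if they have the same code.

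Each $S_{j,r}$ is an antichain. For fixed $j$, their sizes sum to at most $\min(q_jsA,\,q_jA2^{-\|j\|})=s_jq_jA$. By Lemma 1 and (3), the logarithm of the number of codes is at most
$$
C\sum_jq_jAs_j\log(e/s_j)\lesssim\eta^{-1}sA\log^{2d+1}(e/s).
$$

*Accuracy.* Let $\nu$ and $\nu'$ have the same code, and decompose $[0,z/L)$ as above.

Suppose first that some box $R$ of the decomposition, of shape $j$, is greater than or equal to an element of $S_{j,q_j}$. Every element of $S_{j,r+1}$ is greater than or equal to an element of $S_{j,r}$. So there are boxes $R_1\le\dots\le R_{q_j}\le R$ with $R_r\in S_{j,r}$. They all lie in $[0,z/L)$, and $q_j$ distinct tokens were removed from them. Hence $\nu([0,z/L))\ge1$. The same holds for $\nu'$, and $\Phi_\nu(z)=\Phi_{\nu'}(z)=1$.

Otherwise, no box $R$ of the decomposition carries a token at the start of the last round for its shape $j$. Then $\lfloor q_j\nu(R)\rfloor$ equals the number of $r$ with $R\in S_{j,r}$, and so does $\lfloor q_j\nu'(R)\rfloor$. Thus $|\nu(R)-\nu'(R)|\le1/q_j$. Summing over the decomposition gives $|\Phi_\nu(z)-\Phi_{\nu'}(z)|\le\eta$. $\square$

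## 3. Multiscale truncation and the entropy upper bound

Let $\mathcal C(m)$ be the class of functions $\min(1,F_\nu)$ with $\nu$ of mass at most $m$. Let $\mathcal C(\infty)=\bigcup_m\mathcal C(m)$, and put $m_a=2^{a(d-1)}$.

**Lemma 3.** For every integer $a\ge0$ and every $\xi\in(0,1]$:

(i) $H(C\xi2^{-a/2},\mathcal C(m_a))\lesssim m_a\,\xi^{-1}\log^{2d+1}(e/\xi)$;

(ii) $H(C2^{-a/2},\mathcal C(\infty))\lesssim m_a$.

For $d\ge3$, part (ii) also follows from the entropy bound for monotone functions in [GW07].

*Proof.* **Truncation.** Fix a finite measure $\nu$. For $0\le b\le a$, call a dyadic cube $[u,v)$ of side $2^{-b}$ *light* if $\nu([0,v))\le1$. The light cubes form a down-set in $\Gamma_{2^b}$. Let $D_b$ be their union. Then $D_0\subset\dots\subset D_a$, and $F_\nu\le1$ on $D_b$.

The light cubes on one diagonal all lie in $[0,v)$, where $v$ is the upper corner of the last of them. Their total mass is therefore at most one. Summing over the diagonals gives
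$$
\nu(D_b)\le d\,m_b . \tag{4}
$$

On each diagonal take the first cube that is not light, if there is one, and let $E_b$ be the union of these cubes. Then $|E_b|\le d2^{-b}$. On all later cubes of the diagonal we have $F_\nu>1$. Hence $F_\nu>1$ outside $D_b\cup E_b$.

Define disjoint sets
$$W_0=D_0,\qquad W_b=D_b\setminus D_{b-1}\quad(1\le b\le a),\qquad W_{a+1}=E_a .$$
For $b\ge1$ we have $W_b\subset E_{b-1}$. Therefore
$$
|W_b|\le2d\,2^{-b}\quad(0\le b\le a+1),\qquad\min(1,F_\nu)=1\ \text{ outside }\bigcup_bW_b . \tag{5}
$$
All the $W_b$ are determined by $D_0,\dots,D_a$.

**The code for (i).** Suppose that $\nu$ has mass at most $m_a$. Let $\nu_b$ be the restriction of $\nu$ to $D_b$ for $b\le a$, and let $\nu_{a+1}=\nu$. By (4), every $\nu_b$ has mass at most $dm_b$.

Choose a power of two $L$ with $2^{a+2}\xi^{-2}\le L<2^{a+3}\xi^{-2}$. Writing $i=a+1-b$, put
$$
s_b=dm_b/L^{d-1},\qquad\eta_b=\xi2^{-3i/4}.
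$$
Then $s_b\le d2^{-(d-1)}\le1$ and $\log(e/s_b)\lesssim i+\log(e/\xi)$.

The code of $\nu$ consists of $D_0,\dots,D_a$ and, for each $b\le a+1$, the class of $\nu_b$ in Lemma 2 with parameters $L,s_b,\eta_b$. The logarithm of the number of codes is at most
$$
\sum_{b\le a}m_b\log4+C\,\frac{m_a}{\xi}\sum_{i\ge0}2^{-i(d-7/4)}\big(i+\log(e/\xi)\big)^{2d+1}\;\lesssim\;\frac{m_a}{\xi}\log^{2d+1}(e/\xi).
$$

**The brackets.** Fix a representative $\nu$ of a code, and let $\nu'$ have the same code. Each $W_b$ is a union of cells $[z/L,(z+\mathbf1)/L)$ with $z\in\Gamma_L$. If such a cell lies in $W_b$ with $b\le a$, then $[0,(z+\mathbf1)/L)\subset D_b$. Restricting $\nu$ or $\nu'$ to $D_b$ therefore does not change the values of $\Phi$ at $z$ and $z+\mathbf1$. So for every $b\le a+1$ and every $x$ in a cell contained in $W_b$,
$$
\Phi_\nu(z)-\eta_b\le\min(1,F_{\nu'}(x))\le\Phi_\nu(z+\mathbf1)+\eta_b .
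$$
Use these bounds as the bracket on $\bigcup_bW_b$, and let both ends equal $1$ elsewhere.

The increments $\Phi_\nu(z+\mathbf1)-\Phi_\nu(z)$ lie in $[0,1]$ and sum to at most one along each diagonal. By (5), the squared width of the bracket is at most
$$
8\sum_b\eta_b^2|W_b|+2L^{-d}\cdot dL^{d-1}\lesssim\xi^22^{-a}\sum_{i\ge0}2^{-i/2}+\frac1L\lesssim\xi^22^{-a}.
$$
This proves (i).

For (ii), take $\xi=1$, omit $\nu_{a+1}$ from the code, and use the bracket $[0,1]$ on $W_{a+1}$. This adds at most $d2^{-a}$ to the squared width. The bound on the total mass of $\nu$ was used only for $\nu_{a+1}$. $\square$

**Proof of the upper bound in Theorem 3.** Let $\varphi(v)=(\sqrt v-2^{-(d-1)/2})_+$. This function is nondecreasing and Lipschitz on $[0,1]$. For an integer $N\ge0$ and $F\in\mathcal F$, telescoping gives
$$
\sqrt F=\sqrt{\min(F,1/m_{2N+1})}+\sum_{a=0}^{2N}m_a^{-1/2}\,\varphi\big(\min(1,m_aF)\big). \tag{6}
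$$
Here $\min(1,m_aF)\in\mathcal C(m_a)$. A bracket of width $\rho$ for this function, clipped to $[0,1]$, gives a bracket of width at most $Cm_a^{-1/2}\rho$ for the $a$-th summand. We bracket the terms of (6) separately, and add the widths and the entropies.

*The first term* lies in a single bracket of width $2^{-N(d-1)}\le2^{-Nd/2}$.

*The terms $a=N+i$, $1\le i\le N$.* Apply Lemma 3(ii) with parameter $N-\lfloor i/2\rfloor$. The width for this term is at most $C2^{-Nd/2}2^{-i(2d-3)/4}$, and the entropy is at most $Cm_N2^{-(d-1)\lfloor i/2\rfloor}$. The sums over $i$ are $O(2^{-Nd/2})$ and $O(m_N)$.

*The terms $a=N-i$, $0\le i\le N$.* Put $w_i=2^{-i/4}$ if $d\ge3$, and $w_i=1/(N+1)$ if $d=2$. Apply Lemma 3(i) with $\xi_i=w_i2^{-id/2}$. The width for this term is at most $Cw_i2^{-Nd/2}$, and $\sum_iw_i\lesssim1$. The entropies sum to at most
$$
Cm_N\sum_{i=0}^N2^{-i(d-2)/2}\,w_i^{-1}\log^{2d+1}(e/\xi_i).
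$$
For $d\ge3$, the last sum is at most $C\sum_i2^{-i/4}(i+1)^{2d+1}\lesssim1$. For $d=2$, it has $N+1$ terms, each at most $C(N+1)^6$.

Altogether, $H(C2^{-Nd/2},\sqrt{\mathcal F})\lesssim2^{N(d-1)}(N+1)^\kappa$. For $\varepsilon<1$, take the least $N$ with $C2^{-Nd/2}\le\varepsilon$. For $\varepsilon\ge1$, the single bracket $[0,1]$ suffices. $\square$

The lower bound in Theorem 3 is proved in Section 5.

## 4. The rate of the MLE

In this section constants may depend on $d,\tau,V$. Let $P_0$ be the law with density $p_0$, and let $P_n$ be the empirical measure. Following van de Geer's treatment of convex models [vdG], put
$$\psi_f=\frac{f-p_0}{f+p_0}\qquad(f\ge0),$$
with $0/0=0$. The map $s\mapsto(s^2-1)/(s^2+1)$ is increasing and $2$-Lipschitz on $[0,\infty)$. Hence $\psi_f$ is nondecreasing in $f$, and
$$
|\psi_f|\le1,\qquad\|\psi_f-\psi_g\|_{L_2(P_0)}\le2\|\sqrt f-\sqrt g\|_{L_2}. \tag{7}
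$$
Let $\Psi_\delta=\{\psi_p:p\in\mathcal P,\ h(p,p_0)<\delta\}$. Write $H_0$ for bracketing entropy in $L_2(P_0)$.

**Lemma 4.** Under (2), for $0<\delta\le4$ and $0<\varepsilon\le8$,
$$
H_0(\varepsilon,\Psi_\delta)\lesssim\varepsilon^{-2\alpha}\ell(\varepsilon)^\kappa\big(1+\delta^{2\alpha}\ell(\varepsilon)^{3d}\big).
$$

*Proof.* For $k\in\mathbb Z^d$, let $Q_k=\prod_i(2^{k_i},2^{k_i+1}]$, and let $v_k$ be its lower corner. By (2) and Markov's inequality, the boxes with $\|k\|\ge K$ have total $P_0$-mass at most $C2^{-\tau K}$. So we can choose $K\lesssim\ell(\varepsilon)$ such that $T=\bigcup_{\|k\|\le K}Q_k$ satisfies $P_0(T^c)\le\varepsilon^2/16$. On $T^c$ use the bracket $[-1,1]$, which has width at most $\varepsilon/2$.

Let $p\in\mathcal P$ with $h(p,p_0)<\delta$. By monotonicity, $p\ge p(v_k)$ on $Q_{k-\mathbf1}$. Also $p\le2p_0+2(\sqrt p-\sqrt{p_0})^2$. Hence
$$
p(v_k)|Q_k|\le2^d\int_{Q_{k-\mathbf1}}p\le2^{d+1}\big(P_0(Q_{k-\mathbf1})+\delta^2\big)\le\sigma_k^2:=C\big(2^{-\tau\|k\|}+\delta^2\big). \tag{8}
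$$

Map $Q_k$ onto $[0,1)^d$ by $y_i=2-2^{-k_i}x_i$. Restrict the measure $\mu$ in (1) to $\{\theta:\theta_i>2^{k_i}\text{ for all }i\}$, and push it forward by $\theta\mapsto((2-2^{-k_i}\theta_i)_+)_{i\le d}$. The resulting measure has mass at most $p(v_k)$, and its distribution function at $y$ equals $p(x)$. By (8), the function $y\mapsto|Q_k|\,p(x)/\sigma_k^2$ belongs to $\mathcal F$. So a bracket of width $\rho$ for $\sqrt{\mathcal F}$ gives a bracket of $L_2(Q_k)$-width $\sigma_k\rho$ for $\sqrt p$. We may take both ends nonnegative.

Let $w_k=c(1+\|k\|)^{-d}$, with $c$ chosen so that $\sum_{k\in\mathbb Z^d}w_k^2=1/16$. Use $\rho=\varepsilon w_k/\sigma_k$ on $Q_k$. By (7), this gives brackets for $\psi_p1_T$ of width at most $\varepsilon/2$.

The $\sigma_k$ are bounded, and $1/w_k\lesssim\ell(\varepsilon)^d$ for $\|k\|\le K$. Thus $\ell(\varepsilon w_k/\sigma_k)\lesssim\ell(\varepsilon)$. By Theorem 3, the total entropy is at most
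$$
C\varepsilon^{-2\alpha}\ell(\varepsilon)^\kappa\sum_{\|k\|\le K}(\sigma_k/w_k)^{2\alpha}\lesssim\varepsilon^{-2\alpha}\ell(\varepsilon)^\kappa\big(1+\delta^{2\alpha}(1+K)^{3d}\big).\qquad\square
$$

We use two standard inequalities. Let $\mathcal G$ be a class of functions with $|g|\le1$ and $P_0g^2<\sigma^2$. Put
$$Z=\sup_{g\in\mathcal G}|(P_n-P_0)g|,\qquad I=\int_0^\sigma\sqrt{1+H_0(\varepsilon,\mathcal G)}\,d\varepsilon .$$
The bracketing maximal inequality [vdVW, Lemma 3.4.2] and Talagrand's inequality (see [Bo]) state that, with a universal constant $C$,
$$
EZ\le\frac{CI}{\sqrt n}\Big(1+\frac{I}{\sigma^2\sqrt n}\Big), \tag{9}
$$
$$
P\big(Z\ge2EZ+C\sigma\sqrt{y/n}+Cy/n\big)\le e^{-y}\qquad(y>0). \tag{10}
$$
For $\mathcal G=\Psi_\delta$ the supremum can be taken over a countable subclass, so it is measurable. Indeed, rounding $\theta$ upwards shows that every $p\in\mathcal P$ is a pointwise limit of finite mixtures with rational atoms and weights. By Scheffé's lemma, it is also their Hellinger limit.

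**Proof of Theorem 1.** Since $(\hat p_n+p_0)/2\in\mathcal P$ and $\log u\le u-1$,
$$
0\le P_n\log\frac{2\hat p_n}{\hat p_n+p_0}\le P_n\psi_{\hat p_n}.
$$
For every density $p$,
$$-P_0\psi_p=\frac12\int\frac{(p-p_0)^2}{p+p_0}\ge\frac12h^2(p,p_0).$$
Therefore
$$
\tfrac12h^2(\hat p_n,p_0)\le(P_n-P_0)\psi_{\hat p_n}. \tag{11}
$$

Let $\varepsilon_n\le\delta\le4$, and let $Z_\delta$ be the supremum $Z$ for $\mathcal G=\Psi_\delta$. By (7) we may take $\sigma=2\delta$. Since $\alpha<1$ and $\ell(\delta)\lesssim\log n$, Lemma 4 gives
$$
I\lesssim\delta^{1-\alpha}(\log n)^{\kappa/2}+\delta(\log n)^{(\kappa+3d)/2}\lesssim\sqrt n\,\delta\varepsilon_n .
$$
The last step uses $\sqrt n\,\varepsilon_n^{1+\alpha}=(\log n)^{\kappa/2}$ for the first term, and $\sqrt n\,\varepsilon_n\gtrsim n^{1/6}$ for the second.

By (9), $EZ_\delta\lesssim\delta\varepsilon_n$. Apply (10) with $y=cn\delta^2$ and $c$ small. For a sufficiently large constant $C_1$, this gives
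$$
P(Z_\delta\ge\delta^2/8)\le e^{-cn\delta^2}\qquad(C_1\varepsilon_n\le\delta\le4).
$$

By (11), the event $\delta/2\le h(\hat p_n,p_0)<\delta$ implies $Z_\delta\ge\delta^2/8$. This event is empty for $\delta>4$, since $h\le\sqrt2$. For $t\ge C_1\varepsilon_n$, summing over $\delta=2^rt$ gives
$$
P\big(h(\hat p_n,p_0)\ge t\big)\le\sum_{r\ge1}e^{-cn4^rt^2}\le Ce^{-cnt^2},
$$
where we used $n\varepsilon_n^2\gtrsim1$. Integrating this tail gives $E\,h^2(\hat p_n,p_0)\lesssim\varepsilon_n^2+1/n\lesssim\varepsilon_n^2$. $\square$

## 5. Lower bounds

We use a hypercube of densities, as in Assouad's method. To obtain one density that is hard at infinitely many sample sizes, we combine infinitely many hypercubes, an idea that goes back to Birgé [Bi]. The feature specific to this problem is that the perturbations lie along an antichain at the edge of the support, where the density is very small.

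### Construction

By scaling, assume $M=1$ and $B>1$. Choose $j_0\ge3$ so large that $w=2^{1-j_0}$ satisfies $w+(1-w)^{-1}\le B$. For $j\ge j_0$, define the block
$$
R_j=(2^{-j},2^{1-j}]\times(1-2^{1-j},1-2^{-j}]\times(1/2,1]^{d-2}.
$$
Given integers $L_j\ge1$, divide each side of $R_j$ into $L_j$ equal parts. This gives congruent cells of the form $(u,v]$, indexed by $\Gamma_{L_j}$. The sum of the coordinates of the index takes at most $dL_j$ values. So we can select $2K_j$ cells with the same index sum, where
$$K_j=\lfloor L_j^{d-1}/(2d)\rfloor .$$
Group the selected cells of $R_j$ into $K_j$ pairs. They have the following separation property:
$$
Q\cap(0,v']=\emptyset\quad\text{for any two distinct selected cells }Q\text{ and }Q'=(u',v']. \tag{12}
$$
Within a block, this holds because some coordinate of the index of $Q$ exceeds that of $Q'$. For cells in different blocks, either the first or the second coordinate separates $Q$ from $(0,v']$.

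For a cell $Q=(u,v]$, let $g_Q=\sum_\theta1_{(0,\theta]}$, where the sum runs over the $2^d$ vertices $\theta$ of $Q$. Then $g_Q=1$ on $Q$, and $g_Q=0$ outside $(0,v]$. By inclusion–exclusion, $1_Q$ is a sum of the same $2^d$ indicators with signs $\pm1$. Hence both $g_Q+1_Q$ and $g_Q-1_Q$ are combinations of the functions $1_{(0,\theta]}$ with nonnegative coefficients summing to $2^d$.

Put $b_j=2^{-j-d}L_j^{-(d-1)}$. Give each pair $e=(Q,Q')$ a sign $\omega_e\in\{-1,1\}$, and define
$$
f_\omega=\sum_{j\ge j_0}b_j\sum_{e=(Q,Q')\text{ in }R_j}\big(g_Q+g_{Q'}+\omega_e(1_Q-1_{Q'})\big).
$$
This is a nonnegative combination of functions $1_{(0,\theta]}$ with $\theta\in(0,1]^d$. Its coefficients sum to at most $\sum_{j\ge j_0}2^{-j}=w$. The integral $\int f_\omega$ is at most $w$ and does not depend on $\omega$. With $\theta^*=(1,1-w,1,\dots,1)$, set
$$
p_\omega=f_\omega+\Big(1-\int f_\omega\Big)u_{\theta^*}.
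$$
Then $p_\omega\le w+(1-w)^{-1}$, so $p_\omega\in\mathcal P(B,1)$.

The box $(0,\theta^*]$ meets no block. By (12), for a pair $e=(Q,Q')$ in $R_j$,
$$
p_\omega=b_j(1+\omega_e)\ \text{ on }Q,\qquad p_\omega=b_j(1-\omega_e)\ \text{ on }Q' .
$$
Outside $Q\cup Q'$, the density does not depend on $\omega_e$. For every $\omega$, the set $Q\cup Q'$ has probability
$$
\pi_j=2b_j|Q|=2^{3-2d}\,8^{-j}L_j^{-(2d-1)}.
$$
The two possible versions of $\sqrt{p_\omega}$ on $Q\cup Q'$ are at squared $L_2$ distance $2\pi_j$.

**Proof of the lower bound in Theorem 3.** Take $B=2$ and $j_0=3$. Let $L_3=L$ be large, and let $L_j=1$ for $j>3$, so that only $R_3$ contains pairs. The functions $y\mapsto f_\omega(\mathbf1-y)$ belong to $\mathcal F$.

By the Varshamov–Gilbert lemma, there are at least $e^{K_3/8}$ sign vectors at pairwise Hamming distance at least $K_3/4$. The corresponding functions $\sqrt{f_\omega}$ are at pairwise squared distance at least $K_3\pi_3/2\gtrsim L^{-d}$. For small $c$, a bracket of width $cL^{-d/2}$ contains at most one of them. Hence $H(cL^{-d/2},\sqrt{\mathcal F})\gtrsim L^{d-1}$. Given a small $\varepsilon$, take the largest $L$ with $cL^{-d/2}\ge\varepsilon$. $\square$

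**Proof of Theorem 2.** Let $(n_j)_{j\ge j_0}$ be a strictly increasing sequence of integers, all larger than a suitable constant depending on $d$. Take $L_j=\lceil n_j^{1/(2d-1)}\rceil$. Then
$$
n_j\pi_j\le8^{-j},\qquad K_j\gtrsim n_j^{1/3},\qquad r_j:=K_j\pi_j/16\gtrsim8^{-j}n_j^{-\gamma}.
$$
Let the signs $\omega_e$ be independent and uniform. Given $\omega$, let $X_1,X_2,\dots$ be i.i.d. with density $p_\omega$. We claim that, under this joint law,
$$
P\big(h^2(\tilde p_n,p_\omega)<r_j\text{ for some }n\le n_j\big)\le2\cdot8^{-j}+n_je^{-K_j/16}. \tag{13}
$$

The expected number of pairs in $R_j$ that contain one of $X_1,\dots,X_{n_j}$ is at most $K_jn_j\pi_j$. By Markov's inequality, the probability that more than half of these pairs contain such an observation is at most $2\cdot8^{-j}$.

Now fix $n\le n_j$ and condition on $X_1,\dots,X_n$. Suppose that $N\ge K_j/2$ pairs in $R_j$ contain none of these observations. The likelihood does not depend on the signs of those pairs, so these signs are conditionally independent and uniform.

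On each such pair, the triangle inequality shows that at least one of the two signs gives
$$\int_{Q\cup Q'}\big(\sqrt{\tilde p_n}-\sqrt{p_\omega}\big)^2\ge\pi_j/2 .$$
By Hoeffding's inequality, this holds on at least $N/4$ of the pairs, except with conditional probability at most $e^{-N/8}\le e^{-K_j/16}$. When it does, $h^2(\tilde p_n,p_\omega)\ge r_j$. A union bound over $n\le n_j$ proves (13).

(a) Take $n_{j_0}=n$. For large $n$, the right side of (13) at $j=j_0$ is at most $1/2$. The average risk over $\omega$ is then at least $r_{j_0}/2\ge cn^{-\gamma}$. The remaining values of $n$ follow because the minimax risk is nonincreasing in $n$.

For (b) and (c), observe that the right side of (13) is summable in $j$. By the Borel–Cantelli lemma and Fubini's theorem, there is a fixed $\omega$ such that, almost surely under $p_0=p_\omega$,
$$
h^2(\tilde p_n,p_0)\ge c\,8^{-j}n_j^{-\gamma}\quad\text{for all large }j\text{ and all }n\le n_j. \tag{14}
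$$

(b) Take $n_j=2^{j^2}$, enlarging $j_0$ if necessary. If $n_{j-1}<n\le n_j$, then $n_j\le4^jn$ and $j\le1+\sqrt{\log_2n}$. So (14) gives
$$h^2(\tilde p_n,p_0)\ge c\,32^{-j}n^{-\gamma}\ge n^{-\gamma}e^{-C\sqrt{\log n}}$$
for all large $n$.

(c) Choose $n_j$ with $a_{n_j}\le8^{-j}/j$. By (14), $h^2(\tilde p_{n_j},p_0)/(a_{n_j}n_j^{-\gamma})\to\infty$ almost surely. $\square$

## 6. The MLE at the origin

**Proof of Theorem 4.** Let $\hat G$ be the mixing distribution of $\hat p_n$. We first recall the usual optimality conditions (cf. [PW]). Differentiating the log-likelihood of $(1-s)\hat p_n+su_\theta$ at $s=0$ gives $P_n(u_\theta/\hat p_n)\le1$ for every $\theta$. The integral of the left side against $\hat G$ equals one, so equality holds for $\hat G$-almost every $\theta$.

Since $u_\theta(x)>0$ implies $|\theta|\ge|x|$, it follows that
$$
\hat p_n(0)=\int\frac{d\hat G(\theta)}{|\theta|}=\frac1n\sum_{i=1}^n\frac1{\hat p_n(X_i)}\int\frac{u_\theta(X_i)}{|\theta|}\,d\hat G(\theta)\le\frac1n\sum_{i=1}^n\frac1{|X_i|}.
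$$

Write $X_i=(U_{i1}Y_{i1},\dots,U_{id}Y_{id})$. Here the $Y_i$ are drawn from the mixing distribution of $p_0$, the $U_{ik}$ are uniform on $(0,1)$, and all the $Y_i$ and $U_{ik}$ are independent. Let $A$ be the event that all $nd$ uniform variables exceed $n^{-2}$. Then $P(A^c)\le d/n$, and
$$
E\big[\,|X_i|^{-1}1_A\big]\le E|Y_i|^{-1}\Big(\int_{n^{-2}}^1\frac{du}u\Big)^d=p_0(0)(2\log n)^d .
$$
Markov's inequality completes the proof. $\square$
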